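\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{thc}{Theorem C}
\newtheorem*{thd}{Theorem D}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Harmonic representatives of the Whitehead square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Whitehead square in $\pi_{2n-1}(\Sph^n)$ is represented by a smooth harmonic map between round spheres whenever $n$ is a sufficiently large multiple of four. In particular, harmonic maps with non-zero Hopf invariant exist in infinitely many dimensions. They are obtained from solutions of a singular boundary value problem.
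\end{abstract}

\maketitle

\section*{Introduction}

A smooth map $u$ from a closed Riemannian manifold to the unit sphere $\Sph^n\subset\R^{n+1}$ is harmonic if it is critical for $\int\lvert du\rvert^2$, that is, if
$$\Delta u+\lvert du\rvert^2u=0.$$
Yau \cite[Problem 112]{yau} asked for harmonic representatives of the homotopy groups of spheres. We treat the Whitehead square $[\iota,\iota]\in\pi_{2n-1}(\Sph^n)$, where $\iota$ is the class of the identity of $\Sph^n$. For even $n$ it has Hopf invariant two and spans $\pi_{2n-1}(\Sph^n)\otimes\mathbb{Q}$. Two maps are called congruent if they differ by isometries of the domain and of the target.

\begin{main}
For each $j\in\N$ there is an $n_j$ such that for every $n\geq n_j$ divisible by four, each of the classes $\pm[\iota,\iota]$ and $\pm3[\iota,\iota]$ contains at least $j$ pairwise non-congruent smooth harmonic maps $\Sph^{2n-1}\to\Sph^n$ between round spheres.
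\end{main}

These maps have Hopf invariants $\pm2$ and $\pm6$. As far as we know, no harmonic map between round spheres with non-zero Hopf invariant was previously known for any $n\neq2,4,8$.

\medskip

The construction starts from the following ansatz. Identify $\R^n$ with $\HH^{n/4}$ and let $E_1,E_2,E_3$ be left multiplication by the three imaginary units. For $(x,y)\in\Sph^{2n-1}\subset\R^n\times\R^n$ define $p=(p_0,p_1,p_2,p_3)$ and $t$ by
$$p_0=\lvert x\rvert^2-\lvert y\rvert^2,\qquad p_i=2\langle x,E_iy\rangle,\qquad t=\sqrt n\,\lvert p\rvert.$$
With a sign $\sigma=\pm1$ and a function $r$ we associate the map
$$u_r:\Sph^{2n-1}\to\R^n\times\R,\qquad u_r=\Bigl(\frac{\sqrt2\,\sin r(t)}{\lvert p\rvert}\Bigl(p_0x+\sigma\sum_{i=1}^3p_iE_iy\Bigr),\ \cos r(t)\Bigr).$$
As $n\to\infty$, the harmonic map equation for $u_r$ turns into
$$\ddot r+\Bigl(\frac3t-t\Bigr)\dot r=\Bigl(\frac3{t^2}+\frac12\Bigr)\sin r\cos r.$$
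We call this equation the ODE. By a solution of the BVP we mean a smooth solution of the ODE on $[0,\infty)$ with $r(0)=0$, $0<r(t)<\pi$ for $t>0$, and $\lim_{t\to\infty}r(t)=\pi$.

\subsection*{Homotopy class}
The homotopy class of $u_r$ depends only on $\sigma$.

\begin{tha}
Let $r$ solve the BVP and let $n\geq8$ be a multiple of four with $r(\sqrt n)>\frac\pi2$. Then $u_r$ has no zero, and $u_r/\lvert u_r\rvert$ represents $[\iota,\iota]$ if $\sigma=1$ and $3[\iota,\iota]$ if $\sigma=-1$.
\end{tha}

This is proved in Section~\ref{sec2}.

\subsection*{Construction of solutions}
We solve the BVP by shooting from $t=0$. The \textit{nodal number} of $r$ is the number of zeros of $r-\frac\pi2$.

\begin{thb}
For every sufficiently large $k\in\N$ the BVP has a solution $r_k$ with nodal number $2k+1$ which satisfies
\begin{equation}\label{decay}
t\lvert\dot r\rvert\leq2\sin r\quad\text{for all }t,\qquad\sin r=O(t^{-1/2})\quad\text{as }t\to\infty.
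\end{equation}
The initial velocities $\dot r_k(0)$ tend to infinity.
\end{thb}

The proof is given in Section~\ref{sec3}.

\subsection*{Limit configuration}
Each solution of the BVP has a Jacobi operator, which acts on vector-valued functions on $\R^4$. We call the solution \textit{nondegenerate} if this operator has no kernel in a class of bounded functions described in Section~\ref{sec4}. That section contains the proof of the following result.

\begin{thc}
As $k\to\infty$, the solutions $r_k$ converge to $\frac\pi2$ in $C^1$ on compact subsets of $(0,\infty)$. All but finitely many of them are nondegenerate.
\end{thc}

\subsection*{Harmonic maps}
The map $u_r$ is not harmonic and does not take values in $\Sph^n$. In Section~\ref{sec5} we remove both defects by a small perturbation.

\begin{thd}
Let $r$ be a nondegenerate solution of the BVP which satisfies \eqref{decay}, and let $\sigma=\pm1$. There is a constant $C$ such that for all sufficiently large $n$ divisible by four there exists a smooth harmonic map $u:\Sph^{2n-1}\to\Sph^n$ with
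$$\lvert u-u_r\rvert+\Bigl\lvert\frac{\lvert du\rvert^2}{4n}-e(t)\Bigr\rvert\leq Cn^{-1/4},\qquad\text{where }e=\dot r^2+\Bigl(\frac3{t^2}+\frac12\Bigr)\sin^2r.$$
\end{thd}

\medskip

Section~\ref{sec1} reviews earlier work. Section~\ref{sec2} derives the ODE and collects the preliminaries. Sections~\ref{sec3} and~\ref{sec4} concern the BVP alone and do not involve $n$. The Main Theorem is deduced at the end of Section~\ref{sec5}.

\section{Harmonic maps between spheres}\label{sec1}

We recall what is known about the problem and name the sources of the techniques used below.

\medskip

\textbf{Existence problem.} Eells and Sampson \cite{es} found a harmonic map in every homotopy class when the target is compact and non-positively curved. For spheres no such general theorem is available. By Serre \cite{serre}, the only infinite homotopy groups of spheres are $\pi_n(\Sph^n)$ and, for even $n$, $\pi_{2n-1}(\Sph^n)$.

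The first family is now understood. Smith \cite{smith} represented every degree harmonically for $n\leq7$, and this was recently extended to all $n$ by Fu, Hong and Wang \cite{fhw} and in \cite{deg}. In the second family the Hopf fibrations are harmonic, and every class in $\pi_3(\Sph^2)$ has recently been shown to contain a harmonic map \cite{hopf1,hopf2}. For even $n\neq2,4,8$, two is the least positive value of the Hopf invariant \cite{adams}. The Whitehead square is therefore the first case to consider in these dimensions.

\medskip

\textbf{Symmetric constructions.} The classical examples come from harmonic polynomial maps through the join and the Hopf construction, see \cite{smith,dfl,ga}. Clifford systems and isoparametric polynomials have been used for this purpose in \cite{pt,qty}. By a theorem of Wood \cite{wood}, however, every polynomial map $\Sph^{2n-1}\to\Sph^n$ is constant unless $n$ is a power of two.

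Our function $\lvert p\rvert^2$ is one of the isoparametric functions of Ferus, Karcher and M\"unzner \cite{fkm}. For fixed $n$ the ansatz does not reduce the harmonic map equation to an ordinary differential equation. It lies in a larger class of maps which is preserved by that equation, and the ODE appears only in the limit $n\to\infty$.

\medskip

\textbf{High dimensions and shooting.} That elliptic equations in high dimensions approximate parabolic ones is a known principle, see \cite[Section 6]{per} and \cite{davey}. Without the term $\frac12\sin r\cos r$, the ODE is the equation for self-similar shrinking solutions of the harmonic map flow from $\R^4$ to $\Sph^4$. Fan \cite{fan} constructed infinitely many of these by shooting, and their asymptotics are studied in \cite{bb}. We control large initial velocities by comparison with a damped pendulum and a Gronwall estimate. This technique is taken from Bizo\'n and Chmaj \cite{bc}, Gastel \cite{ga} and Siffert \cite{si}.

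\medskip

\textbf{Remaining cases.} Our proof uses compactness arguments and gives no explicit value of $n_1$. It does not cover $n\equiv2\bmod4$ or the other non-zero multiples of $[\iota,\iota]$.

\section{Preliminaries}\label{sec2}

In the first two subsections we introduce the class of maps in which we work and derive the ODE. The next two treat the initial value problem, and the last one contains the proof of Theorem~A.

\smallskip

From now on $M$ denotes $\Sph^{2n-1}$ with its standard metric multiplied by $4n$. This scaling does not affect harmonicity. The symbol $\Delta$ always denotes the Laplacian of $M$, and $\lvert\nabla u\rvert$ is the Hilbert--Schmidt norm.

\subsection{A class of maps}
Write $Z=(x,y)$ and put $P_0Z=(x,-y)$ and $P_iZ=(E_iy,-E_ix)$. These four maps are symmetric, orthogonal and anticommute, and $p_j=\langle P_jZ,Z\rangle$. The map $\xi=\sqrt n\,p$ sends $M$ onto the closed ball of radius $\sqrt n$ in $\R^4$. On $\R^4$ we use the notation
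$$\xi=(\xi_0,\xi'),\quad t=\lvert\xi\rvert,\quad\omega=\xi/t,\quad D=\sum_{j=0}^3\partial_j^2-t\partial_t,\quad d\gamma=\exp(-t^2/2)\,d\xi.$$
The operator $D$ is symmetric with respect to $\gamma$.

Let $\OO(3)$ act on the last three coordinates of $\R^4$. A map $\phi=(\Phi,\varphi):\R^4\to\R^4\times\R$ is called \textit{equivariant} if $\Phi$ commutes with this action and $\varphi$ is invariant. Its \textit{lift} is
$$\hat\phi=\bigl(A(Z)\Phi(\xi),\varphi(\xi)\bigr):M\to\R^n\times\R,\qquad A(Z)\Phi=\sqrt2\Bigl(\Phi_0x+\sigma\sum_{i=1}^3\Phi_iE_iy\Bigr).$$

\begin{lemma}\label{formulas}
Let $\phi=(\Phi,\varphi)$ and $\phi^*=(\Phi^*,\varphi^*)$ be smooth and equivariant.
\begin{enumerate}
\item[(i)] We have $\langle\hat\phi,\hat\phi^*\rangle=\langle\phi,\phi^*\rangle+\langle S(p)\Phi,\Phi^*\rangle$, where
$$S(p)=\begin{pmatrix}p_0&\sigma p'^{\,T}\\ \sigma p'&-p_0I_3\end{pmatrix}$$
has operator norm $\lvert p\rvert$.
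\item[(ii)] On functions of $\xi$, the Laplacian $\Delta$ acts as $D_n=D-n^{-1}t^2\partial_t^2$.
\item[(iii)] The map $\Delta\hat\phi$ is the lift of the equivariant map
$$D_n\phi-\tfrac12(\Phi,0)+\bigl(n^{-1/2}B\Phi+n^{-1}(\tfrac14\Phi-t\partial_t\Phi),\,0\bigr),$$
where $B\Phi=(\partial_0\Phi_0+\sigma\operatorname{div}'\Phi',\ \sigma\nabla'\Phi_0-\partial_0\Phi')$ and primes refer to the last three coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $2\lvert x\rvert^2=1+p_0$, $2\lvert y\rvert^2=1-p_0$ and $\langle E_iy,E_jy\rangle=\delta_{ij}\lvert y\rvert^2$. The $p_j$ are harmonic quadratic polynomials and the vectors $P_jZ$ are orthonormal. Hence on $M$
$$\nabla\xi_j=\frac{P_jZ-p_jZ}{2\sqrt n},\quad\langle\nabla\xi_i,\nabla\xi_j\rangle=\delta_{ij}-\frac{\xi_i\xi_j}n,\quad\Delta\xi_j=-\xi_j,\quad\Delta Z=-\frac{2n-1}{4n}Z.$$
This gives (ii). Since $A$ is linear in $Z$, it also gives
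$$\Delta(A\Phi)=A(Z)\Bigl(D_n\Phi-\frac{2n-1}{4n}\Phi-\frac1nt\partial_t\Phi\Bigr)+\frac1{\sqrt n}\sum_{j=0}^3A(P_jZ)\partial_j\Phi.$$
The last sum equals $\sqrt2$ times
$$\partial_0\Phi_0\,x+\sum_{i=1}^3(\partial_i\Phi_0-\sigma\partial_0\Phi_i)E_iy-\sigma\sum_{i,j=1}^3\partial_j\Phi_i\,E_iE_jx.$$
By equivariance the matrix $(\partial_j\Phi_i)_{i,j\geq1}$ is symmetric. So the double sum equals $-(\operatorname{div}'\Phi')x$, and (iii) follows.
\end{proof}

Inserting these formulas into $2\langle\nabla u,\nabla u^*\rangle=\Delta\langle u,u^*\rangle-\langle\Delta u,u^*\rangle-\langle u,\Delta u^*\rangle$, we obtain
\begin{equation}\label{pair}
\langle\nabla\hat\phi,\nabla\hat\phi^*\rangle=\Gamma(\phi,\phi^*)+R_n(\phi,\phi^*),\qquad\Gamma(\phi,\phi^*)=\langle\nabla\phi,\nabla\phi^*\rangle+\tfrac12\langle\Phi,\Phi^*\rangle.
\end{equation}
Here $R_n$ is bilinear in $(\phi,\nabla\phi)$ and $(\phi^*,\nabla\phi^*)$. As $n\to\infty$, its coefficients tend to zero uniformly on compact subsets of $\R^4$.

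\subsection{Deduction of the ODE}
The map $u_r$ is the lift of
$$\psi=(\Psi,\cos r),\qquad\Psi=\sin r(t)\,\omega,$$
and $\Gamma(\psi,\psi)$ is the function $e$ of Theorem~D. The ODE gives
\begin{equation}\label{sincos}
D\cos r=-e\cos r,\qquad D\sin r=\Bigl(\frac3{t^2}+\frac12-e\Bigr)\sin r,
\end{equation}
or equivalently
\begin{equation}\label{limit}
D\psi-\tfrac12(\Psi,0)+e\psi=0.
\end{equation}
We will see in the next subsection that $\psi$ is smooth at the origin.

\begin{lemma}\label{approx}
If $r$ solves the BVP and satisfies \eqref{decay}, then the three quantities $\Delta u_r+eu_r$, $\lvert u_r\rvert^2-1$ and $\lvert\nabla u_r\rvert^2-e$ are $O(n^{-1/4})$, uniformly on $M$.
\end{lemma}

\begin{proof}
By \eqref{decay} and the ODE, $\nabla\psi$ and $t\partial_t\psi$ are bounded and $\lvert\partial_t^2\psi\rvert\leq C(1+t)^{-1/2}$. As $t\leq\sqrt n$, the first estimate follows from Lemma~\ref{formulas}\,(iii) and \eqref{limit}.

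Next, $\lvert u_r\rvert^2=1+n^{-1/2}m$ with $m=\langle S(\xi)\Psi,\Psi\rangle=t\sin^2r\,\langle S(\omega)\omega,\omega\rangle$. The functions $m$, $t\partial_tm$ and $\nabla^2m$ are bounded on $\R^4$. Thus $\lvert u_r\rvert^2-1$ and $\Delta\lvert u_r\rvert^2$ are $O(n^{-1/2})$. The last estimate now follows from $\lvert\nabla u_r\rvert^2=\frac12\Delta\lvert u_r\rvert^2-\langle u_r,\Delta u_r\rangle$.
\end{proof}

\subsection{Initial value problem}
Let $v>0$ and $\delta=v^{-2}$. In terms of $\rho(s)=r(s/v)$ the ODE reads
$$\rho''+\Bigl(\frac3s-\delta s\Bigr)\rho'=\Bigl(\frac3{s^2}+\frac\delta2\Bigr)\sin\rho\cos\rho.$$
The substitution $\rho=s\mu$ gives $\mu''+\frac5s\mu'=F(\delta,s^2,\mu,s\mu')$ with an entire function $F$. By the usual contraction argument this equation has a unique smooth solution with $\mu(0)=1$ near $s=0$. It is even, analytic and depends continuously on $\delta\geq0$. The solution $\rho$ exists for all $s$ because the nonlinearity is bounded.

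Thus there is a unique smooth solution $r$ of the ODE with $r(0)=0$ and $\dot r(0)=v$. It is odd, so the associated map $\psi$ is smooth. As $v\to\infty$, the functions $r(s/v)$ converge in $C^1$ on compact subsets of $[0,\infty)$ to the solution $\rho_0$ with $\delta=0$.

\subsection{Large initial velocities}
From now on we write $h=r-\frac\pi2$.

\begin{lemma}\label{large}
Let $0<\eta\leq\frac12$ and $T>0$. There are $R>0$ and $v_0>0$ such that for $\dot r(0)=v\geq v_0$
\begin{enumerate}
\item[(i)] $\lvert h\rvert+t\lvert\dot h\rvert\leq\eta$ on $[R/v,T]$,
\item[(ii)] $0<r<\pi$ and $t\lvert\dot r\rvert\leq2\sin r$ on $(0,T]$.
\end{enumerate}
Moreover, the number of zeros of $h$ in $(0,T)$ tends to infinity with $v$.
\end{lemma}

\begin{proof}
In the variable $\tau=\log s$ the function $\rho_0$ solves the pendulum equation $\rho_{\tau\tau}+2\rho_\tau=3\sin\rho\cos\rho$. The Lyapunov function $\rho_\tau^2+3\cos^2\rho$ decreases strictly from its limit $3$ at $\tau=-\infty$. Hence $0<\rho_0<\pi$ and $s\lvert\rho_0'\rvert<\sqrt3\sin\rho_0$, and $(\rho_0,s\rho_0')$ converges to $(\frac\pi2,0)$. This equilibrium is a focus with exponents $-1\pm i\sqrt2$. So $\rho_0-\frac\pi2$ has infinitely many simple zeros, which proves the last claim.

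For $W=t^2\dot r^2+3\cos^2r$ the ODE yields
$$t\dot W=2(t^2-2)t^2\dot r^2+t^3\dot r\sin r\cos r\leq3t^2W.$$
Therefore $W\leq\exp(3T^2/2)\,W(R/v)$ on $[R/v,T]$. Choosing first $R$ and then $v_0$ large makes $h(R/v)$ and $W(R/v)$ as small as we wish. This proves (i). Claim (ii) follows from (i) on $[R/v,T]$, and from the convergence to $\rho_0$ on $(0,R/v]$.
\end{proof}

\subsection{The homotopy class}
Recall that $[\iota,\iota]$ is the Pontryagin--Thom class of the link $\{x=0\}\cup\{y=0\}$ in $M$, framed by $x$ and $y$ respectively. Its multiples are unchanged by a reflection of the target, since $[-\iota,-\iota]=[\iota,\iota]$.

Let $\Sp(n/4)$ be the group of $\HH$-linear isometries of $\R^n$. It acts diagonally on $M$ and on the first factor of $\R^n\times\R$. Suppose that a continuous map $u=(U,w):M\to\Sph^n$ commutes with these actions. Then $U(x,y)$ is fixed by the isotropy group of $(x,y)$ and so lies in $\HH x+\HH y$.

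The orbits of $\HH$-linearly dependent pairs form $\HH P^1=\Sph^4$. Over this space the lines $\HH x+\HH y$ form a vector bundle $L$ of real rank four, and $u$ defines a section of the unit sphere bundle of $L\oplus\R$. Let $d(u)$ be its intersection number with the section $(0,1)$. In other words, $d(u)$ counts the zeros of $U$ at which $w=1$. We normalize signs so that the unique zero of the section $x$ of $L$ counts $+1$.

\begin{lemma}\label{class}
For $n\geq8$ the map $u$ represents $\frac12d(d-1)[\iota,\iota]$, where $d=d(u)$.
\end{lemma}

\begin{proof}
By the polar decomposition, every orbit in $M$ contains exactly one pair $x,y\in\HH^2\subset\HH^{n/4}$ whose matrix is Hermitian and positive semidefinite. These pairs form a closed $5$-ball with boundary $\HH P^1$. So the maps $u$ under consideration correspond to the maps from this ball to $\Sph^8\subset\HH^2\times\R$ whose boundary values lie in $L\oplus\R$. Sections of an $\Sph^4$-bundle over $\Sph^4$ are determined up to homotopy by their intersection number with a fixed section, and $\pi_5(\Sph^8)=0$. Hence the homotopy class of $u$ depends only on $d$.

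The total count of zeros of any section of $L$ is $1$. Replacing $w$ by $-w$ therefore replaces $d$ by $1-d$, and we may assume $d\geq1$.

Consider the Pontryagin--Thom map of the disjoint spheres $\{x=jy\}$, $1\leq j\leq d$, framed by $x-jy$. It commutes with $\Sp(n/4)$, has intersection number $d$, and factors through a wedge of $d$ copies of $\Sph^n$. By Hilton's theorem \cite{hilton}, $\pi_{2n-1}$ of this wedge is the direct sum of $d$ copies of $\pi_{2n-1}(\Sph^n)$ and of the cyclic groups generated by the Whitehead products of pairs of summands. The map to the $j$-th summand is a function of $x-jy\in\R^n$ and hence null-homotopic. For $i<j$, the orientation preserving linear map $(x,y)\mapsto(x-iy,x-jy)$ identifies the $i$-th and the $j$-th sphere with the framed link defining $[\iota,\iota]$. So each of the $\frac12d(d-1)$ pairs contributes $[\iota,\iota]$.
\end{proof}

\begin{proof}[Proof of Theorem A]
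The map $u_r=(U,w)$ commutes with $\Sp(n/4)$. By Lemma~\ref{formulas}\,(i) we have $\lvert U\rvert^2\geq(1-\lvert p\rvert)\sin^2r$. So $U$ can vanish only if $p=0$, where $w=1$, or if $\lvert p\rvert=1$, where $w<0$. In particular $u_r$ has no zero.

In the chart $x=cy$, $c\in\HH$, of $\HH P^1$, the section $U$ is a positive multiple of
$$\bigl((\lvert c\rvert^2-1)c+2\sigma\operatorname{Im}c\bigr)y.$$
The points of $\HH P^1$ with $p=0$ are $c=\pm1$. At both of them the bracket has differential $\operatorname{diag}(2,2\sigma,2\sigma,2\sigma)$. Thus $d=2\sigma$, and Lemma~\ref{class} completes the proof.
\end{proof}

\section{Construction of infinitely many solutions of the BVP}\label{sec3}

For a solution $r$ of the ODE put $a=t\dot h$ and $b=\sin h\cos h$. Then
\begin{equation}\label{ab}
t\dot a=(t^2-2)a-(3+\tfrac12t^2)b,\qquad t\dot b=a\cos2h.
\end{equation}
We first describe the behavior of $r$ for $t\geq4$.

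\begin{lemma}\label{far}
\begin{enumerate}
\item[(i)] If $a>\lvert b\rvert$ at some $t_1\geq4$, then $a>\lvert b\rvert$ for all $t\geq t_1$. The same is true for the inequality $a<-\lvert b\rvert$.
\item[(ii)] Suppose that $0<h(4)<\frac\pi2$ and that $\lvert a\rvert\leq\lvert b\rvert$ on $[4,\infty)$. Then $0<h<\frac\pi2$ on $[4,\infty)$, and $t^{-1/2}\tan h$ has a finite positive limit.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as $a\geq\lvert b\rvert$ and $t\geq4$, the equations \eqref{ab} give $t(\dot a\pm\dot b)\geq(\frac12t^2-6)a\geq0$. Together with the symmetry $h\mapsto-h$ this proves (i).

In case (ii), the function $q=a/b=t\frac{d}{dt}\log\tan h$ satisfies $\lvert q\rvert\leq1$. Hence $h$ stays in $(0,\frac\pi2)$. By \eqref{ab},
$$t\dot q=t^2(q-\tfrac12)-(2q+3+q^2\cos2h),$$
and the last bracket has absolute value at most $6$. If $q-\frac12\geq7t^{-2}$ at some point, then this inequality and $t\dot q\geq1$ hold from there on, contradicting $q\leq1$. The case $q-\frac12\leq-7t^{-2}$ is excluded in the same way. So $\lvert q-\frac12\rvert<7t^{-2}$, and integration gives the claim.
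\end{proof}

\begin{proof}[Proof of Theorem B]
We find $r_k$ between two solutions which satisfy the two inequalities of Lemma~\ref{far}\,(i). Take $v_0$ from Lemma~\ref{large} with $\eta=\frac12$ and $T=4$.

\smallskip

\textit{First Step: the winding angle.}
The curve $(h,t\dot h)$ starts at $(-\frac\pi2,0)$. It avoids the origin because $r\equiv\frac\pi2$ solves the ODE. Choose its polar angle continuously with value $\pi$ at $t=0$, and let $\Theta(v)$ be the angle at $t=4$. Then $\Theta$ is continuous. At each zero of $h$ the angle passes downwards through an odd multiple of $\frac\pi2$. So $\Theta(v)\to-\infty$ as $v\to\infty$, by Lemma~\ref{large}.

For every large $k$ we can therefore choose a compact interval $I_k\subset[v_0,\infty)$ on which $\lvert\Theta+2\pi k\rvert\leq\frac\pi3$ and at whose endpoints $\Theta+2\pi k$ takes the two values $\pm\frac\pi3$. For $v\in I_k$ the function $h$ has exactly $2k+1$ zeros in $(0,4)$, and $0<h(4)\leq\frac12$.

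\smallskip

\textit{Second Step: shooting.}
Let $I_k^\pm$ be the set of all $v\in I_k$ such that $\pm a>\lvert b\rvert$ at some $t\geq4$. These sets are open in $I_k$, and they are disjoint by Lemma~\ref{far}\,(i). At the endpoints of $I_k$ we have $a(4)=\pm\sqrt3\,h(4)$, so each of the two sets contains an endpoint. Since $I_k$ is connected, some $v_k\in I_k$ belongs to neither.

By Lemmas~\ref{large}\,(ii) and~\ref{far}\,(ii), the solution $r_k$ with initial velocity $v_k$ solves the BVP, has nodal number $2k+1$ and satisfies \eqref{decay}. Finally, $\Theta(v_k)\to-\infty$ implies $v_k\to\infty$.
\end{proof}

We note for later use that $h_k=r_k-\frac\pi2$ satisfies
\begin{equation}\label{lin}
t\lvert\dot h_k\rvert\leq h_k\qquad\text{for }t\geq4.
\end{equation}

\section{Limit configuration}\label{sec4}

The convergence statement of Theorem~C is contained in Lemma~\ref{large}\,(i). In this section we use it to prove nondegeneracy.

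Let $r$ solve the BVP. A \textit{Jacobi field} is a smooth equivariant map $\phi=(\Phi,\varphi)$ on $\R^4$ such that $\phi$ and $\nabla\phi$ are bounded, $\langle\phi,\psi\rangle=0$ and
\begin{equation}\label{jac}
D\phi-\tfrac12(\Phi,0)+e\phi+2\Gamma(\psi,\phi)\psi=0.
\end{equation}
We call $r$ \textit{nondegenerate} if every Jacobi field vanishes.

Equation \eqref{jac} is invariant under $\OO(4)$. The isotypic components of a Jacobi field are averages over this group, so they are again Jacobi fields. Moreover, every $\OO(3)$-invariant vector field on $\Sph^3$ is a gradient. Hence it suffices to consider Jacobi fields of the form
\begin{equation}\label{mode}
\phi=f(t)\,Y(\omega)\,(\cos r\,\omega,-\sin r)+g(t)\,(\nabla^{\Sph^3}Y,0),
\end{equation}
where $Y$ is the $\OO(3)$-invariant spherical harmonic of degree $\ell\geq0$. We refer to $\ell$ as the degree of $\phi$.

\subsection{Degree at least two}

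\begin{lemma}\label{high}
If $r$ satisfies \eqref{decay}, then every Jacobi field of degree $\ell\geq2$ vanishes.
\end{lemma}

\begin{proof}
We use the ground state inequality: if $m$ is a positive radial function with $Dm+Vm\leq0$ for $t>0$, then $\int((\partial_t\alpha)^2-V\alpha^2)\,d\gamma\geq0$ for all $\alpha\in C_c^1(\R^4\setminus\{0\})$. If $\lvert V\rvert\leq C(1+t^{-2})$, a cut-off extends this to bounded $\alpha$ with bounded gradient.

We apply it to $\sin r$ and to $m=t^{2/3}\sin r$. By \eqref{sincos} and \eqref{decay},
$$\frac{Dm}m=\frac{3+\frac{16}9+\frac43t\dot r\cot r}{t^2}-\frac16-e\leq\frac8{t^2}-\frac16-e.$$
We obtain
\begin{align*}
\int\Bigl((\partial_t\alpha)^2+\Bigl(\frac3{t^2}+\frac12-e\Bigr)\alpha^2\Bigr)d\gamma&\geq0,\\
\int\Bigl((\partial_t\alpha)^2+\Bigl(\frac8{t^2}-e\Bigr)\alpha^2\Bigr)d\gamma&\geq\frac16\int\alpha^2\,d\gamma.
\end{align*}
On the other hand, multiplying \eqref{jac} by $\phi$ gives
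$$\int\bigl(\lvert\nabla\Phi\rvert^2+(\tfrac12-e)\lvert\Phi\rvert^2\bigr)\,d\gamma+\int\bigl(\lvert\nabla\varphi\rvert^2-e\varphi^2\bigr)\,d\gamma=0.$$
On each sphere about the origin, $\varphi$ is a spherical harmonic of degree $\ell\geq2$, with eigenvalue at least $8$. The components of $\Phi$ are sums of spherical harmonics of degrees $\ell-1$ and $\ell+1$, with eigenvalues at least $3$ and $15$ respectively. So both integrals are non-negative, and their vanishing forces $\varphi$ and the part of $\Phi$ of degree $\ell+1$ to be zero. The first conclusion gives $f=0$. The second then gives $g=0$, since $\nabla^{\Sph^3}Y$ has a non-zero part of degree $\ell+1$.
\end{proof}

\subsection{Degrees zero and one}
For $\ell=0$, equation \eqref{jac} becomes
$$J_0f:=Df-\Bigl(\frac3{t^2}+\frac12\Bigr)\cos2r\,f=0.$$
For $\ell=1$ we have $\Delta_{\Sph^3}(Y\omega)=-\Delta_{\Sph^3}(\nabla^{\Sph^3}Y)=-6Y\omega+2\nabla^{\Sph^3}Y$, where the Laplacian acts on components. Thus \eqref{jac} becomes
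$$J_1\begin{pmatrix}f\\g\end{pmatrix}:=\begin{pmatrix}Df+6t^{-2}\cos r\,(g-f\cos r)-\frac12\cos2r\,f\\[2pt] Dg-2t^{-2}(g-f\cos r)+(e-\frac12)g\end{pmatrix}=0.$$
The operator $J_1$ is symmetric for the product $\int(ff^*+3gg^*)\,d\gamma$. Dilations and translations of $\R^4$ and rotations of the target lead to the identities
\begin{gather*}
J_0(t\dot r)=2t\dot r+\sin r\cos r,\\
J_1\begin{pmatrix}\dot r\\t^{-1}\sin r\end{pmatrix}=\begin{pmatrix}\dot r\\t^{-1}\sin r\end{pmatrix},\qquad
J_1\begin{pmatrix}1\\\cos r\end{pmatrix}=-\frac12\begin{pmatrix}\cos2r\\\cos r\end{pmatrix}.
\end{gather*}
The first is obtained by differentiating the ODE, the second by applying $\partial_0$ to \eqref{limit}, and the third from \eqref{sincos}. Integrating by parts, we see that Jacobi fields satisfy
\begin{align}
&\int f\,(2t\dot r+\sin r\cos r)\,d\gamma=0&&\text{if }\ell=0,\label{o0}\\
&\int\Bigl(f\dot r+3g\,\frac{\sin r}t\Bigr)d\gamma=\int(f\cos2r+3g\cos r)\,d\gamma=0&&\text{if }\ell=1.\label{o1}
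\end{align}
The next lemma allows us to pass to the limit $k\to\infty$ in these relations. We write $z=f$ if $\ell=0$ and $z=(f,g)$ if $\ell=1$.

\begin{lemma}\label{dom}
There is a constant $C$ such that the following holds for all large $k$.
\begin{enumerate}
\item[(i)] A Jacobi field of $r_k$ of degree $\ell\in\{0,1\}$ with $\lvert z(1)\rvert+\lvert\dot z(1)\rvert=1$ satisfies $\lvert z\rvert\leq Ct^{-3/2-\ell}$ for $t\leq1$ and $\lvert z\rvert\leq Ct^C$ for $t\geq1$.
\item[(ii)] Put $\epsilon_k=\lvert h_k(1)\rvert+\lvert\dot h_k(1)\rvert$. Then $\lvert h_k\rvert+t\lvert\dot h_k\rvert$ is at most $C\epsilon_kt^{-3/2}$ for $t\leq1$ and at most $C\epsilon_kt$ for $t\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On compact subintervals of $(0,\infty)$ the coefficients of $J_\ell$ are bounded uniformly in $k$, and hence so are $z$ and $\dot z$. Three regions remain.

\smallskip

\textit{Large $t$.} By \eqref{decay} we have $\lvert Dz\rvert\leq C_0\lvert z\rvert$ for $t\geq1$, with $C_0$ independent of $k$. So $D\lvert z\rvert\geq-C_0\lvert z\rvert$ wherever $z\neq0$. Put $m=C_0+1$ and choose $T\geq1$ with $Dt^m<-C_0t^m$ for $t\geq T$. Then $\lvert z\rvert/t^m$ has no positive local maximum in $(T,\infty)$. It tends to zero at infinity because $z$ is bounded. Hence it is bounded by its value at $T$.

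\smallskip

\textit{The region $R/v_k\leq t\leq t_0$.} In the variable $\tau=\log t$ the equation takes the form
$$z_{\tau\tau}+2z_\tau+B_\ell z=O\bigl(t^2+\lvert h_k\rvert+t\lvert\dot h_k\rvert\bigr)\,(\lvert z\rvert+\lvert z_\tau\rvert),$$
with $B_0=3$ and $B_1=\operatorname{diag}(0,1)$. The characteristic exponents of the left-hand side are $-1\pm i\sqrt2$ for $\ell=0$ and $0,-2,-1,-1$ for $\ell=1$. Their real parts are at least $-1-\ell$. By Lemma~\ref{large}\,(i) we can fix $t_0$ and $R$ so that the coefficient on the right is as small as we wish in this region, for all large $k$. Variation of constants and Gronwall's inequality, applied backwards from $t_0$, then give
$$\lvert z\rvert+t\lvert\dot z\rvert\leq Ct^{-3/2-\ell}.$$

\textit{The region $t\leq R/v_k$.} We claim that the supremum of $\lvert z\rvert$ over this region is at most a constant times the value of $\lvert z\rvert+t\lvert\dot z\rvert$ at $R/v_k$. Otherwise, along a subsequence, we could normalize the fields $\phi(\xi/v_k)$ so that their supremum over the ball of radius $R$ is $1$ while their Cauchy data on its boundary tend to zero. These fields solve the rescaled system \eqref{jac}, whose coefficients are bounded on this ball uniformly in $k$. By the equation for $z$ they tend to zero uniformly outside any neighborhood of the origin. By the interior gradient estimate they are uniformly Lipschitz near the origin. So they tend to zero uniformly, a contradiction. This proves (i).

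\smallskip

For (ii) we regard the ODE as the linear equation
$$Dh_k+\Bigl(\frac3{t^2}+\frac12\Bigr)\frac{\sin2h_k}{2h_k}\,h_k=0.$$
The argument for $\ell=0$ gives the claim on $[R/v_k,4]$, and \eqref{lin} extends it to $t\geq4$. On $(0,R/v_k]$ we have $\lvert h_k\rvert+t\lvert\dot h_k\rvert\leq4$. The value of this expression at $R/v_k$ converges to $\lvert\rho_0(R)-\frac\pi2\rvert+R\lvert\rho_0'(R)\rvert>0$. So the claim holds in this region as well.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that infinitely many $r_k$ are degenerate. By Lemma~\ref{high}, along a subsequence they have non-zero Jacobi fields of a fixed degree $\ell\in\{0,1\}$. We normalize these as in Lemma~\ref{dom}. A further subsequence converges in $C^1_{\mathrm{loc}}(0,\infty)$ to a non-zero solution $z$ of $J_\ell z=0$, where $J_\ell$ is now formed with $r\equiv\frac\pi2$.

The limit $z$ grows at most polynomially at infinity. Hence $t^3\exp(-t^2/2)\dot z$ has a limit at infinity, which must be zero, and it follows that $\dot z$ grows at most polynomially too. So the integrations by parts below produce no boundary terms at infinity.

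\smallskip

\textit{First Case: $\ell=1$.} The limit satisfies $Df+\frac12f=0$ and $Dg+t^{-2}g=0$. By Lemma~\ref{dom} and \eqref{decay}, the integrands in \eqref{o1} are bounded by $Ct^{-7/2}$ near the origin of $\R^4$ and by a fixed polynomial elsewhere. Dominated convergence gives
$$\int_0^\infty f\,t^3\exp(-t^2/2)\,dt=0,\qquad\int_0^\infty\tilde g\,t\exp(-t^2/2)\,dt=0,$$
where $\tilde g=tg$. The two differential equations can be written as
\begin{align*}
\tfrac{d}{dt}\bigl(t^3\exp(-t^2/2)\,\partial_tf\bigr)&=-\tfrac12t^3\exp(-t^2/2)\,f,\\
\tfrac{d}{dt}\bigl(t\exp(-t^2/2)\,\partial_t\tilde g\bigr)&=-t\exp(-t^2/2)\,\tilde g.
\end{align*}
Thus $t^3\partial_tf$ and $t\partial_t\tilde g$ tend to zero as $t\to0$. This excludes the singular behaviors $f\sim t^{-2}$ and $\tilde g\sim\log t$. So $f$ and $\tilde g$ are smooth radial functions of polynomial growth on $\R^4$ and $\R^2$, respectively. They satisfy the eigenvalue equation of the Ornstein--Uhlenbeck operator with eigenvalues $\frac12$ and $1$. In every dimension the radial spectrum of this operator is $\{0,2,4,\dots\}$. Hence $f=g=0$, a contradiction.

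\smallskip

\textit{Second Case: $\ell=0$.} By Lemma~\ref{dom}\,(ii) we may assume that $h_k/\epsilon_k$ converges to a non-zero solution $H$ of $J_0H=0$ of polynomial growth. The weighted Wronskian $t^3\exp(-t^2/2)(f\dot H-\dot fH)$ is constant and tends to zero at infinity. So $f$ is a non-zero multiple of $H$.

We divide \eqref{o0} by $\epsilon_k$. The integrands are then bounded by $Ct^{-3}$ near the origin and by a fixed polynomial elsewhere, so
$$\int_0^\infty H\,(2t\dot H-H)\,t^3\exp(-t^2/2)\,dt=0.$$
Differentiating $J_0H=0$ gives $J_0(t\dot H)=2t\dot H-H$. Hence this integral equals the boundary term $\lim_{t\to0}t^2(H_\tau^2-HH_{\tau\tau})$. At the regular singular point $t=0$ we have
$$H=\frac ct\Bigl(\cos(\sqrt2\log t+\vartheta)+O(t^2)\Bigr),\qquad c\neq0,$$
and this expansion may be differentiated. The boundary term is therefore $2c^2\neq0$. This contradiction completes the proof.
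\end{proof}

\section{Construction of the harmonic maps}\label{sec5}

Fix $r$ and $\sigma$ as in Theorem~D, put $K=1+\sup e$, and let $n\geq12$. Constants $C$ may depend on $r$ but not on $n$. We will solve the equation
$$\cF(u):=\Delta u+\lvert\nabla u\rvert^2u+K(1-\lvert u\rvert^2)u=0$$
for maps $u:M\to\R^{n+1}$ close to $u_r$, and show afterwards that $\lvert u\rvert=1$.

Let $\cP$ be the space of lifts of equivariant polynomial maps. Denote by $X^0$ and $X^1$ its closures with respect to the norms
$$\lVert u\rVert_0=\sup\lvert u\rvert,\qquad\lVert u\rVert_1=\sup\lvert u\rvert+\sup\lvert\nabla u\rvert.$$
By Lemma~\ref{formulas}, if $u_1,u_2,u_3\in\cP$, then $\Delta u_1$, $\langle u_1,u_2\rangle u_3$ and $\langle\nabla u_1,\nabla u_2\rangle u_3$ lie in $\cP$. Polynomial approximation and averaging over $\OO(3)$ show that $u_r$ is a $C^2$-limit of elements of $\cP$. Thus $u_r\in X^1$ and $\cF(u_r)\in X^0$. Lemma~\ref{approx} gives
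\begin{equation}\label{error}
\lVert\cF(u_r)\rVert_0\leq Cn^{-1/4}.
\end{equation}

Let $\nu=(0,-1)$ be the south pole. We write
$$\cF(u_r+\zeta)=\cF(u_r)+\cL\zeta+\cM\zeta+\cN(\zeta),$$
where $\cL\zeta=\Delta\zeta-2K\langle\nu,\zeta\rangle\nu$ is the linearization at the constant map $\nu$,
\begin{align*}
\cM\zeta={}&\bigl(\lvert\nabla u_r\rvert^2+K(1-\lvert u_r\rvert^2)\bigr)\zeta+2\langle\nabla u_r,\nabla\zeta\rangle u_r\\
&-2K\bigl(\langle u_r,\zeta\rangle u_r-\langle\nu,\zeta\rangle\nu\bigr),
\end{align*}
and $\cN$ collects the quadratic and cubic terms. Both $\cM$ and $\cN$ map $X^1$ to $X^0$. By \eqref{decay}, the functions $\sqrt e$ and $\lvert u_r-\nu\rvert$ are at most $C(1+t)^{-1/2}$. With Lemma~\ref{approx} we get the pointwise estimate
\begin{equation}\label{M}
\lvert\cM\zeta\rvert\leq C\bigl((1+t)^{-1/2}+n^{-1/8}\bigr)\bigl(\lvert\zeta\rvert+\lvert\nabla\zeta\rvert\bigr).
\end{equation}
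On the unit ball of $X^1$ we have
\begin{equation}\label{N}
\lVert\cN(\zeta)-\cN(\zeta^*)\rVert_0\leq C\bigl(\lVert\zeta\rVert_1+\lVert\zeta^*\rVert_1\bigr)\lVert\zeta-\zeta^*\rVert_1.
\end{equation}
The next two lemmas invert the linear part with bounds independent of the dimension.

\begin{lemma}\label{G}
There is a compact operator $G:X^0\to X^1$ with $G\cP=\cP$, $\cL G=\mathrm{id}$ and $\lVert G\rVert\leq C$.
\end{lemma}

\begin{proof}
Let $\zeta=(U,w)\in\cP$ be the lift of $(\Phi,\varphi)$, and fix $Z\in M$. The linear map $\Lambda:\R^{2n}\to\R^n$, $\Lambda Z^*=A(Z^*)\Phi(\xi(Z))$, satisfies $\Lambda\Lambda^T=2\lvert\Phi\rvert^2I_n$ and $\Lambda Z=U(Z)$. It agrees with $dU$ on the orthogonal complement of $Z,P_0Z,\dots,P_3Z$, which has codimension at most five. Taking the scaling of the metric into account, we find
$$\lvert\nabla U\rvert^2\geq\frac{n-5}{4n}\,2\lvert\Phi\rvert^2\geq\frac18\lvert U\rvert^2.$$
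At a maximum of $\lvert U\rvert^2$ we have $\langle U,\Delta U\rangle+\lvert\nabla U\rvert^2\leq0$. Hence $\lVert U\rVert_0\leq8\lVert\Delta U\rVert_0$. The maximum principle also gives $2K\lVert w\rVert_0\leq\lVert\Delta w-2Kw\rVert_0$. So $\lVert\zeta\rVert_0+\lVert\Delta\zeta\rVert_0\leq C\lVert\cL\zeta\rVert_0$.

On a closed manifold of non-negative Ricci curvature the heat semigroup $T_s=\exp(s\Delta)$ satisfies $2s\lvert\nabla T_s\alpha\rvert^2\leq T_s(\alpha^2)$ for all smooth functions $\alpha$, see \cite[Theorem 4.7.2]{bgl}. Summing over components gives the same inequality for vector-valued maps. Since $\zeta=\int_0^\infty\exp(-s)\,T_s(\zeta-\Delta\zeta)\,ds$, we obtain
$$\sup\lvert\nabla\zeta\rvert\leq\sqrt{\pi/2}\,\lVert\zeta-\Delta\zeta\rVert_0.$$
Altogether $\lVert\zeta\rVert_1\leq C\lVert\cL\zeta\rVert_0$.

For each $m$, the operator $\cL$ preserves the finite-dimensional space of those elements of $\cP$ which are restrictions of polynomials of degree at most $m$. Being injective, it is therefore bijective on $\cP$. Its inverse extends by continuity to the desired operator $G$, and $\cL G=\mathrm{id}$ holds in the sense of distributions. Compactness follows from the $W^{2,q}$-estimates on the fixed manifold $M$.
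\end{proof}

\begin{lemma}\label{inverse}
For large $n$ the operator $\mathrm{id}+\cM G$ is invertible on $X^0$, and its inverse has norm at most $C$.
\end{lemma}

\begin{proof}
Since $\cM G$ is compact and $\cP$ is dense, it suffices to prove $\lVert f\rVert_0\leq C\lVert f+\cM Gf\rVert_0$ for $f\in\cP$. If this fails, then along a sequence $n\to\infty$ there are $f_n\in\cP$ with $\lVert f_n\rVert_0=1$ such that $\zeta_n=Gf_n$ satisfies
\begin{equation}\label{contra}
\lVert f_n+\cM\zeta_n\rVert_0=\lVert(\cL+\cM)\zeta_n\rVert_0\to0.
\end{equation}
Write $\zeta_n=\hat\phi_n$. We have $\lVert\zeta_n\rVert_1+\lVert\Delta\zeta_n\rVert_0\leq C$. By Lemma~\ref{formulas} and \eqref{pair}, on each ball in $\R^4$ the maps $\phi_n$, $\nabla\phi_n$ and $D_n\phi_n$ are bounded for large $n$, by a constant which does not depend on the ball. By the interior $W^{2,q}$-estimates in $\R^4$, a subsequence converges in $C^1_{\mathrm{loc}}$ to an equivariant map $\phi$ which is bounded and has bounded gradient. By \eqref{contra} it solves
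$$D\phi-\tfrac12(\Phi,0)+e\phi+2\Gamma(\psi,\phi)\psi-2K\langle\psi,\phi\rangle\psi=0,$$
and so it is smooth.

Combining this equation with \eqref{limit}, we see that $\chi=\langle\psi,\phi\rangle$ satisfies $D\chi=2(K-e)\chi$. Multiplication by $\chi$ and integration with respect to $\gamma$ give $\chi=0$. Thus $\phi$ is a Jacobi field, and $\phi=0$ because $r$ is nondegenerate.

Consequently $\lvert\zeta_n\rvert+\lvert\nabla\zeta_n\rvert\to0$ uniformly on $\{t\leq T\}$, for every $T$. By \eqref{M} we get $\limsup\lVert\cM\zeta_n\rVert_0\leq CT^{-1/2}$ for every $T$, so $\lVert\cM\zeta_n\rVert_0\to0$. Now \eqref{contra} contradicts $\lVert f_n\rVert_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem D]
The map $u=u_r+Gf$ solves $\cF(u)=0$ if
$$f=-(\mathrm{id}+\cM G)^{-1}\bigl(\cF(u_r)+\cN(Gf)\bigr).$$
By \eqref{error}, \eqref{N} and Lemmas~\ref{G} and~\ref{inverse}, for large $n$ the right-hand side is a contraction of a ball of radius $Cn^{-1/4}$ in $X^0$. We obtain a weak solution $u\in C^1$ with $\lVert u-u_r\rVert_1\leq Cn^{-1/4}$. It is smooth by elliptic regularity.

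The equation $\cF(u)=0$ implies
$$\tfrac12\Delta(\lvert u\rvert^2-1)=\bigl(K\lvert u\rvert^2-\lvert\nabla u\rvert^2\bigr)(\lvert u\rvert^2-1).$$
By Lemma~\ref{approx} the first factor on the right is $K-e+O(n^{-1/4})$, which is positive for large $n$. The maximum principle gives $\lvert u\rvert\equiv1$. So $u$ is a harmonic map into $\Sph^n$. Its energy density on the unit sphere is $\lvert du\rvert^2=4n\lvert\nabla u\rvert^2$, and the asserted estimate follows from Lemma~\ref{approx}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The function $e$ belonging to $r_k$ is bounded and has $e(0)=4\dot r_k(0)^2$. By Theorems~B and~C we can therefore choose $j$ nondegenerate solutions of the BVP which satisfy \eqref{decay} and have pairwise different values of $\sup e$.

For both signs $\sigma$ and all large $n$ divisible by four, Theorem~D turns them into $j$ harmonic maps. Each is uniformly close to the corresponding $u_r$. By Theorem~A it represents $[\iota,\iota]$ if $\sigma=1$ and $3[\iota,\iota]$ if $\sigma=-1$. For large $n$ the $j$ maps have different values of $\sup\lvert du\rvert$, so they are pairwise non-congruent. Composing with a reflection of $\Sph^{2n-1}$ gives the classes $-[\iota,\iota]$ and $-3[\iota,\iota]$.
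\end{proof}

\end{document}
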